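\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mR}{\mathbb R}
\newcommand{\mC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\title{Rank rigidity for analytic Hadamard manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complete, simply connected, real analytic Riemannian manifold of
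non-positive curvature. We show that if $X$ has higher rank, then it is a
Riemannian product or a symmetric space. This is the conclusion of the rank
rigidity theorem of Ballmann and Burns-Spatzier, but nothing is assumed about
isometries, volume, or lower curvature bounds.

As applications we obtain (1) diameter rigidity for the Tits boundary of $X$,
(2) the detection of splittings of $X$ by its asymptotic cones, and (3) rank
rigidity for all complete non-positively curved Einstein manifolds.
\end{abstract}

\maketitle

\section{Introduction.}

A {\it Hadamard manifold} is a complete, simply connected Riemannian manifold of
non-positive sectional curvature. The {\it rank} of a geodesic is the dimension
of the space of parallel Jacobi fields along it, and the rank of the manifold is
the least rank of a geodesic. Riemannian products, and symmetric spaces
containing $2$-flats, have {\it higher rank}, i.e.\ rank at least two. The rank
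rigidity theorem says that there are no other examples, provided the isometry
group is large enough to make the geodesic flow recurrent. Neither higher rank
nor the conclusion of the theorem refers to a group, and our goal is to show
that for analytic metrics no group is needed:

\begin{ThmA}[Higher rank $\Rightarrow$ product or symmetric]
Let $X$ be a real analytic Hadamard manifold of higher rank. Then $X$ is a
non-trivial Riemannian product, or an irreducible symmetric space of non-compact
type and rank at least two.
\end{ThmA}

The proof has two parts. If $X$ has rank $k$, a generic geodesic lies in a unique
$k$-flat, and these {\it regular} flats move in a family. A line in such a flat
is {\it focal} if some non-zero infinitesimal deformation of the flat vanishes
along it. In a symmetric space, the focal lines are those parallel to a wall.
A $2$-plane in a regular flat is {\it elliptic} if it contains a geodesic of rank
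$k$ but no focal line. (See Section 2 for details.) In Section 3 we prove:

\begin{ThmB}[Focal lines $\Rightarrow$ product or symmetric]
Let $X$ be a non-flat real analytic Hadamard manifold of higher rank. If $X$ has
no elliptic plane, then its holonomy group is not transitive on the unit sphere.
In particular, $X$ satisfies the conclusion of Theorem A.
\end{ThmB}

Most of the work goes into showing that the hypothesis always holds. An elliptic
plane still has {\it complex} focal lines, which form an algebraic curve. In
Section 4 we use convexity to show that the Jacobi fields vanishing at a point of
the plane cannot depend rationally on that point. This fact takes the place of
recurrence. In Section 5 we deduce that part of the curve is parallel for a
natural connection on the space of flats, which the curvature of that connection
forbids. This gives:

\begin{ThmC}[Higher rank $\Rightarrow$ focal lines]
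A non-flat real analytic Hadamard manifold of higher rank has no elliptic plane.
\end{ThmC}

\noindent Theorem A follows at once from Theorems B and C. Section 6 contains the
following applications to an arbitrary analytic Hadamard manifold:
\begin{itemize}
\item its Tits boundary has diameter $\pi$ only if it is a product or a higher
rank symmetric space,
\item it splits if and only if its asymptotic cone splits, a fact proved by
Francaviglia-Lafont \cite{FrLa} in the presence of a compact quotient,
\item rank rigidity holds for complete Einstein manifolds of any volume.
\end{itemize}

\vskip 10pt

Rank rigidity was proved by Ballmann \cite{Ba1} and Burns-Spatzier \cite{BuSp}
for quotients of finite volume and bounded curvature, building on \cite{BBE}.
Eberlein-Heber \cite{EbH} weakened these hypotheses to the duality condition,
Watkins \cite{Wa} extended the result to manifolds without focal points, and
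Heber \cite{He} settled the homogeneous case. For CAT(0)-spaces there is a
theorem of Stadler \cite{St} assuming a periodic flat, and the recent preprint
\cite{RR} treats all geometric group actions. Each of these results uses
isometries, and the problem of weakening such hypotheses is recorded in
\cite{BeSa}. Assuming only completeness, Bettiol-Schmidt \cite{BeSc} proved rank
rigidity in dimension three. Theorem A applies in every dimension and rank, but
we make no claim about metrics that are merely smooth.

\section{Background material on flats.}

Throughout, $X$ is a real analytic Hadamard manifold of dimension $n$ and rank
$k$. We will use the following standard facts.
\begin{itemize}
\item The norm of a Jacobi field is convex, and bounded Jacobi fields are
parallel.
\item The union $\Par(v)$ of the geodesics parallel to $\gamma_v$ is a complete
totally geodesic submanifold, on which $v$ extends to a parallel field
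\cite[\S 2]{BGS}. It has no boundary because the metric is analytic.
\item The holonomy algebra is spanned by the endomorphisms given by $R$ and its
covariant derivatives at one point \cite[III.9]{KN}.
\item If the holonomy group is not transitive on the unit sphere, then $X$ is a
product or an irreducible symmetric space of rank $\geq 2$ (de Rham, Berger
\cite{Ber}, Simons \cite{Si}).
\end{itemize}

By analyticity, the initial values of the parallel Jacobi fields along $\gamma_v$
form the space
\begin{equation}\label{Fv}
F(v)=\{w : (\nabla_v^jR)(w,v)v=0 \text{ for all } j\geq 0\}.
\end{equation}
We call $v$ and $\gamma_v$ {\it regular} if $\dim F(v)=k$. The regular vectors
form the complement of a proper analytic subset. The map $v\mapsto F(v)$ is
analytic on them, and extends to a meromorphic map into the Grassmannian. Until
Section 6 we assume that $k\geq2$ and $m:=n-k\geq1$.

\begin{Lem}[Regular flats]\label{flat}
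If $v$ is regular, then $\Par(v)$ is a $k$-flat tangent to $F(v)$.
\end{Lem}

\begin{proof}
A horizontal curve $v_s$ in $TX$ with velocity in $F(v_s)$ varies $\gamma_v$
through parallel Jacobi fields, hence through parallel geodesics. So $\Par(v)$
has tangent space $F(v)$. Take $w\in F(v)$ and an analytic curve
$E_s\in F(v+sw)$, and differentiate the equations \eqref{Fv} at $s=0$. Each term
not involving $\dot E$ has all its entries tangent to $\Par(v)$, and has the
parallel field $v$ in a curvature slot. These terms vanish, so $\dot E\in F(v)$.

Thus at every regular $v$, the derivative of $F(\cdot)$ vanishes in the directions
of $F(v)$. It follows that $F(w)=F(v)$ for $w\in F(v)$ near $v$, so $R$ vanishes
on $F(v)$. The same holds at nearby points of $\Par(v)$, which is therefore flat.
\end{proof}

The regular vectors are thus foliated by the tangent bundles of these {\it regular
flats}. Those near a given regular flat $F$ form an analytic manifold $\cF$ of
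dimension $2m$. Its tangent space at $F$ is a space $\cJ$ of sections of the normal
bundle $N$ of $F$, each of which is a Jacobi field along every line in $F$. For
$v\in T_xF$ and $J,J'\in\cJ$, set
$$\theta_x(v)(J,J')=\langle\nabla_vJ,J'\rangle-\langle J,\nabla_vJ'\rangle .$$
This is constant along lines. Hence $\theta(J,J')$ is dual to a Killing field of
$F$, and $\theta_x(v)$ is linear in the Pl\"ucker coordinates $(v,x\wedge v)$ of
the line. It is the pullback of the standard symplectic form under the map
$\cJ\to N_x\oplus N_x$, $J\mapsto(J(x),\nabla_vJ)$, between spaces of equal
dimension.

\begin{Def}
A line in $F$ is {\em focal} if its form $\theta_x(v)$ is degenerate, or
equivalently if some non-zero $J\in\cJ$ vanishes along it. An affine $2$-plane in
$F$ is {\em regular} if it contains a regular line, and {\em elliptic} if it is
regular and contains no focal line.
\end{Def}

\begin{Lem}[Parallel lines]\label{par}
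\ \begin{enumerate}
\item A line in $F$ is regular if and only if no non-zero $J\in\cJ$ is bounded
along it. This depends only on the direction of the line.
\item If a regular plane $\sigma$ contains a focal line, then all lines in
$\sigma$ parallel to it are focal.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Each $|J|$ is convex on $F$. So if $J$ is bounded along a line, it is bounded,
hence parallel, along all parallel lines. If the line is regular, so are its
neighbors, and $J$ vanishes on an open set. Conversely, a line along which no
$J\neq0$ is bounded is not focal. Every Jacobi field along it normal to $F$ then
comes from $\cJ$, so none is parallel.

(2) Let $v,w$ be an orthonormal frame of $\sigma$, and let $J\neq0$ vanish on a
line with direction $v$. Then $\nabla_vJ=0$ and $R(J,v)v=0$ on $\sigma$. Put
$$\alpha=R(v,w)J,\qquad\beta=R(w,J)v,\qquad\gamma=R(J,v)w .$$
The Bianchi identity gives $\alpha+\beta+\gamma=0$. Polarizing the Jacobi equation
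gives $\alpha-\beta+\gamma=0$.

Suppose that not all the parallel lines are focal, so that $\theta_x(v)$ is
non-degenerate for $x$ in a dense subset of $\sigma$. Fix such an $x$. For any
$\xi\in N_x$ there is a $B\in\cJ$ with $B(x)=0$ and $\nabla_vB=\xi$. Put
$\xi'=\nabla_wB$. Differentiating $R(w,v)v=0$ and $R(v,w)w=0$ along a family of
flats through $x$ tangent to $B$, we get
\begin{align*}
R(\xi',v)v+R(w,\xi)v+R(w,v)\xi&=0,\\
R(\xi,w)w+R(v,\xi')w+R(v,w)\xi'&=0.
\end{align*}
Pairing the first with $J$ gives $\alpha=\gamma$, whence $\alpha=\beta=\gamma=0$.
Pairing the second with $J$ then gives $R(J,w)w=0$. So on $\sigma$ we have
$\nabla^2J=0$ and $R(J,u)u=0$ for all $u$ tangent to $\sigma$. Thus $J$ is an
affine function times a parallel field, which is a Jacobi field along every line
in $\sigma$. As $\sigma$ is regular, $J$ vanishes on $\sigma$, contradicting (1).
\end{proof}

By (1), there is a regular direction at every $x\in F$. Hence
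$$L_x=\{J\in\cJ: J(x)=0\}$$
has dimension $m$. It is isotropic for every $\theta_x(v)$.

Finally, let $\cP$ be the bundle over $\cF$ of orthonormal frames
$(x;e_1,\dots,e_k)$ tangent to the flats. It is a principal bundle with group
$\operatorname{Isom}(\mR^k)$. Normal variations define a connection on $\cP$, whose
horizontal space we identify with $\cJ$. Along a horizontal vector $A$, the point
$x$ has velocity $A(x)$ and the vector $e_a$ has derivative $\nabla_{e_a}A$. We
write $[A,B]^h$ for the horizontal part of a bracket. A {\it rotation} is a vertical
field which turns the frame about $x$.

The canonical $1$-form of $TX$, pulled back by a tangent vector with fixed
coordinates in the frame, is a component of the connection form. Its differential
restricts to $\theta$ on horizontal vectors, and makes horizontal and vertical
vectors orthogonal. This gives the first two of the following facts.
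\begin{itemize}
\item[(F1)] For horizontal $A,B$, the vertical part of $[A,B]$ is, up to sign, the
Killing field $\theta(A,B)$.
\item[(F2)] If horizontal fields $A,B,G$ are pairwise orthogonal for
$\theta(e_a)$, the cyclic sum of $\theta(e_a)([A,B]^h,G)$ is zero.
\item[(F3)] The fibers of $\cP\to X$ are tangent to the sum of $L$ and the
rotations. So $[A,B]^h$ and $[\varrho,A]$ lie in $L$, whenever $A,B$ lie in $L$ and
$\varrho$ is a rotation.
\end{itemize}

\section{From focal lines to holonomy.}

In this section we prove Theorem B. Consider the $2n$-dimensional manifold of pairs
$(F,v)$, with $F\in\cF$ and $v\neq0$ tangent to $F$. Let $\tau(F,v)=v\in TX$, and
let $D$ be the analytic subset where $v$ spans a focal line.

Assume there is no elliptic plane. By Lemma \ref{par}(2), the algebraic cone
$D\cap T_xF$ meets almost every $2$-plane in $T_xF$, so it has dimension $k-1$.
Hence $D$ contains an analytic hypersurface on which $\tau$ has constant rank.
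After shrinking, its image is a submanifold $\cS\subset TX$ of some codimension
$c\geq1$, and the fibers have dimension $c-1$. For $u\in\cS$, write
$\Par(u)=\mR^j\times Y$, where $Y$ has no Euclidean factor. Note that $u$ is tangent
to $\mR^j$.

\vskip 5pt
\noindent{\bf Claim 1:} We have $\dim Y\geq c$.

\begin{proof}
Suppose first that $c=1$. The indeterminacy set of a meromorphic map has codimension
at least two, so $F(\cdot)$ is analytic at a generic point $u=\tau(F,u)$ of $\cS$.
By continuity, $F(\tau(F',v))$ is the tangent space of $F'$ for all $(F',v)$ near
$(F,u)$. Take $J\neq0$ vanishing along $\gamma_u$. It lies in the kernel of $d\tau$,
so the tangent space of the flat is stationary in the direction $J$. This says that
$J(x)=0$ and $\nabla J(x)=0$, which forces $J=0$. So $c\geq2$.

The flats in the fiber over $u$ all lie in $\Par(u)$. Each is the parallel set of
one of its lines, so it contains the factor $\mR^j$ through $x$. As they are
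distinct, each also contains a non-zero vector of $T_xY$. Fix one of them, $F$, and
a regular $w\in T_xF$. The map $J\mapsto\nabla_wJ$ embeds the tangent space of the
fiber into $T_xY\cap N_x$. Hence $\dim Y\geq(c-1)+1$.
\end{proof}

The condition $w\in T\Par(u)$ is equivalent to the analytic equation
$d(\exp u,\exp w)^2=|u-w|^2$, since a flat triangle extends analytically to a flat
plane. Stratifying this set, we may shrink $\cS$ so that $\Par(u)$ depends
analytically on $u\in\cS$.

\vskip 5pt
\noindent{\bf Claim 2:} The vertical part of any tangent vector to $\cS$ at $u$ is
orthogonal to $T_xY$.

\begin{proof}
Take a curve $u_s$ in $\cS$. Parametrize the submanifolds $\Par(u_s)$ smoothly, with
variation field $G$, and extend $u_s$ to a parallel field $U_s$ on $\Par(u_s)$. For
$a,b$ tangent to $\Par(u)$,
$$\langle\nabla_a\nabla_sU,b\rangle=\langle R(a,G)U,b\rangle
=\langle R(U,b)a,G\rangle=0 .$$
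So the tangential part of $\nabla_sU$ is a parallel field on $\Par(u)$, and is
therefore tangent to the Euclidean factor.
\end{proof}

The vectors whose vertical part is orthogonal to $T_xY$ form a subspace of
$T_u(TX)$ of codimension $\dim Y$. By the two Claims, this subspace equals
$T_u\cS$. In particular all Levi-Civita horizontal fields are tangent to $\cS$, and
so are their iterated brackets. These brackets give the action of $R$ and its
covariant derivatives on $u$. Thus the holonomy orbit of $u$ is orthogonal at $u$ to
the non-zero subspace $T_xY\subset u^\perp$. This concludes the proof of Theorem B.
\qed

\section{Complex lines in an elliptic plane.}

Let $\sigma$ be a regular plane, with orthonormal coordinates $(x_1,x_2)$. From now
on we use the same letters for real objects and their complexifications. Let $\Pi$
be the projective plane of complex lines in $\sigma$, including the line at infinity
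$\ell_\infty$. Let $x^*\subset\Pi$ be the pencil of lines through $x$. For the line
$\ell=\{x_2=ax_1+b\}$ put $\theta(\ell)=\theta_x(e_1+ae_2)$, where $x\in\ell$. This
extends to a linear function of the homogeneous coordinates of $\ell$. We rotate
coordinates, when necessary, so that the lines under discussion have finite slope.

Let $C\subset\Pi$ be the reduced curve $\det\theta=0$. The points $\ell_i$ of
$C\cap x^*$ are the {\it roots} at $x$. We call $x$ {\it simple} if $x^*$ meets $C$
transversally at smooth points. For a smooth point $\ell$ of $C$, there is just one
point $p(\ell)\in\ell$ whose pencil is tangent to $C$ at $\ell$. As $\ell$ runs over
a component $\Gamma$, these points trace the dual curve $\Gamma^\vee\subset\sigma$.

Put $S=S_x=\theta_x(e_2)^{-1}\theta_x(e_1)$. Its eigenvalues are $-a_i$, where $a_i$
is the slope of $\ell_i$. We do not assume that $S$ is diagonalizable. Let
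$\cJ=\bigoplus\cE_i$ be the decomposition into generalized eigenspaces, with
projections $\pi_i$. It is orthogonal for $\theta_x(e_1)$ and $\theta_x(e_2)$. As
$L_x$ is Lagrangian for both forms, it is $S$-invariant. So $L_x=\bigoplus K_i$,
with $K_i$ Lagrangian in $\cE_i$, and
\begin{equation}\label{SB}
\nabla_{e_1}B=\nabla_{e_2}(SB)\qquad\text{for }B\in L_x .
\end{equation}
The $\cE_i$ are algebraic functions of $x$ on the whole complex plane. The $K_i$ are
so far defined only near real points, where the Jacobi equation extends
holomorphically.

Near a line through a real point $x$, let $\Lambda$ be the sheaf of meromorphic maps
$s:\Pi\to\cJ$ such that the Jacobi field $s(\ell)|_\ell$, taken near $x$, depends
holomorphically on $\ell$. It contains the holomorphic maps, and $\theta s$ is
holomorphic for $s\in\Lambda$. Given a line $\lambda$ and a function
$Y:\lambda\to\cJ$, define
$$s_Y(\ell)=(S_y+a)^{-1}Y(y),\qquad y=\ell\cap\lambda .$$
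If $Y$ is rational, so is $s_Y$.

\begin{Lem}[Residues]\label{res}
Let $\ell_i$ be a root at a simple point $x$, and $\lambda\neq\ell_i$ a line through
$x$.
\begin{enumerate}
\item For $y$ near $x$, the space $K_i(y)$ consists of the residues of the forms
$s\,da$, $s\in\Lambda$, on the pencil $y^*$ at its root near $\ell_i$.
\item For holomorphic $Y$, we have $s_Y\in\Lambda$ near $\ell_i$ if and only if
$\pi_iY\in K_i$ along $\lambda$. The $s_Y$, for $Y$ in a frame of $K_i$, together with
a frame of a complement to $K_i$ in $\cJ$, form a basis of $\Lambda$.
\item The formula in (1) continues the holomorphic bundle $K_i$ to a neighborhood of
every point of $\ell_i\setminus\{p(\ell_i)\}$. It is spanned by sections which are
rational along $\ell_i$. For generic $\sigma$, their first derivatives in all
directions of $\cP$ are rational along $\ell_i$ as well.
\end{enumerate}
\end{Lem}

\begin{proof}
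If $s\in\Lambda$, then $s(\ell)(y)$ is holomorphic on $y^*$, so the residue of $s$
lies in $L_y$. On $y^*$ we have $s=(S+a)^{-1}h$ with $h$ holomorphic. Hence the
residue $B$ lies in $\cE_i$, and $s$ has the same polar part as $(S+a)^{-1}B$.
Conversely, let $Y$ take values in $K_i$. By \eqref{SB}, the field $s_Y(\ell)|_\ell$
has value $0$ and derivative $\nabla_{e_2}Y$ at $y$. So $s_Y\in\Lambda$, and its
residue is $Y$. This proves (1) and (2).

The residue makes sense on every pencil through a point near $\ell_i$ that is
transverse to $C$. By (2), the determinant of a basis of $\Lambda$ has a pole of order
$\dim K_i$ along $C$. Polar parts are determined by residues, so on each such pencil
the residues span a space of that dimension. Finally, write $s=h/q^r$, where $q$ is a
local equation for $C$. For $y\in\ell_i$, the residue is a polynomial in $y_1$ divided
by a power of $(q_a-y_1q_b)(\ell_i)$. For generic $\sigma$, both $q$ and a basis of
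$\Lambda$ vary holomorphically with the plane. Differentiating under the contour
integral then gives residues of the same kind.
\end{proof}

For the rest of this section, $\sigma$ is elliptic. For a real vector $v\neq0$, let
$E(v)$ be the complexified space of fields in $\cJ$ bounded on rays with direction
$v$. By Lemma \ref{par}, $E(v)\cap E(-v)=0$ for regular $v$, hence for all but
finitely many directions in $\sigma$. Convexity of $|J|$ gives:
\begin{equation}\label{lim}
\begin{gathered}
\text{if $J_r\to J$ and $J_r(x_r)=0$, where the real points $x_r$}\\
\text{tend to infinity in the direction $v$, then $J\in E(v)$.}
\end{gathered}
\end{equation}

The {\it seam} is the set of lines in $C\setminus\{\ell_\infty\}$ with real direction.
These lines are not real, as $\sigma$ is elliptic. Removing the seam and the points
over $\ell_\infty$ from the normalization of $C$ leaves connected open sets, which we
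call {\it pieces}. Two pieces are {\it adjacent} if they lie on opposite sides of an
arc of the seam.

A line in a piece has exactly one real point, given by $x_1=-\im b/\im a$. So
$\Lambda$ is defined along every piece. The map from a piece to the real plane is
proper, so the number of roots in the piece is the same positive number at all simple
real points. By the identity theorem, a rational map which lies in $\Lambda$ near one
generic point of a piece does so near all generic points of that piece.

\begin{Lem}[Crossing the seam]\label{seam}
Let $s$ be meromorphic near a generic point $\ell_0$ of the seam, with poles only on
$C$. If $s$ lies in $\Lambda$ on both sides of the seam, then $s$ is holomorphic.
\end{Lem}

\begin{proof}
Suppose $s$ has a pole of order $r\geq1$. Then $J=q^rs$ restricts to a non-zero
holomorphic function on $C$, and $J(\ell)$ vanishes along $\ell$ by the definition of
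$\Lambda$. Let $v$ be the direction of $\ell_0$. As $\ell\to\ell_0$ from the two sides,
the real point of $\ell$ tends to infinity in the directions $v$ and $-v$. By
\eqref{lim}, the limit of the complex line $\mC J(\ell)$ lies in $E(v)\cap E(-v)=0$, a
contradiction.
\end{proof}

\begin{Lem}[No rational sections]\label{rat}
Let $Y$ be a rational function on a real line $\lambda\subset\sigma$, with $Y(x)\in L_x$
for $x$ in an interval. Then $Y=0$. Consequently, every line in $\sigma$ is regular.
\end{Lem}

\begin{proof}
Generic points of $\lambda$ are simple. By Lemma \ref{res}, $s_Y$ lies in $\Lambda$ on
every piece. If $Y\neq0$, then $s_Y$ has a pole along some component of $C$. By Lemma
\ref{seam} that component has no seam, so it consists of the lines with a fixed
non-real direction. The leading coefficient $J(\ell)$ of $s_Y$ is rational on this
component and vanishes along $\ell$. By \eqref{lim}, the limit of $\mC J(\ell)$ at
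$\ell_\infty$ lies in every $E(v)$, which is impossible.

If $J$ is bounded along a line $\lambda(t)$, then $tJ$ is a Jacobi field along it, and
so is the restriction of some $J_1\in\cJ$. The function $J_1-tJ$ takes values in
$L_{\lambda(t)}$, so $J=0$.
\end{proof}

\begin{Lem}[No real points]\label{real}
We have $\ell_\infty\notin C$. Hence $C$ has no real points, its components have degree
at least two, and ellipticity is an open condition on $\sigma$.
\end{Lem}

\begin{proof}
Suppose a branch of $C$ passes through $\ell_\infty$. Along it $b\to\infty$, and $a$ is
a convergent Puiseux series in $1/b$ with limit $a_0$. In particular $b\,a'(b)\to0$. The
spaces $\ker\theta(\ell)$ converge along the branch to a space $\cE_0$ of dimension
$\nu>0$. For $\ell$ with non-real direction, let $K(\ell)\subset\ker\theta(\ell)$ be the
space of fields vanishing along $\ell$. It depends holomorphically on $\ell$, once we
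remove isolated jumps in dimension. It is the kernel of a map to $N_x\oplus N_x$ which
pulls the symplectic form back to $\theta(\ell)$, so $\dim K(\ell)\geq\nu/2$.

Choose determinations of $a(b)$ for $\re b\gg0$ and for $\re b\ll0$. For real $r$ with
$|r|$ large, put $\epsilon=\im a(r)$, which is non-zero since $C$ contains no real affine
line. Set $b=r(1+\epsilon\zeta)$, where $\zeta$ ranges over
$\Omega=\{1+\im a_0\re\zeta>0\}$. Locally uniformly in $\zeta$, we have
$\im a(b)=\epsilon(1+o(1))$. So the real point of the line $(a,b)$ is
$r(\xi(\zeta)+o(1))$, where
$$\xi(\zeta)=-\im\zeta\cdot(1,\re a_0)+(1+\im a_0\re\zeta)\cdot(0,1).$$
By \eqref{lim}, all limits of $K$ as $r\to\pm\infty$ lie in $\cE_0\cap E(\pm\xi(\zeta))$.
By Lemma \ref{rat} these two spaces meet trivially, so each has dimension exactly $\nu/2$.

Thus as $r\to+\infty$, the spaces $K$ converge locally uniformly to
$\cE_0\cap E(\xi(\zeta))$. This limit is holomorphic in $\zeta$. It is constant along the
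curves on which the direction of $\xi$ is constant, so it is constant. The directions of
$\xi$ fill an open half-circle. By convexity, the fields in the limit are bounded in both
boundary directions of this half-circle, contradicting Lemma \ref{rat}.

For the last sentence, note that every projective line in $\Pi$ has a real point, and
that the real points of $\Pi$ form a compact set.
\end{proof}

Call a set of roots at a simple real point {\it rich} if two of its members lie in
adjacent pieces.

\begin{Lem}[Counting pieces]\label{rich}
The set of all roots on a component $\Gamma$ is rich. If $\Gamma$ is not a conic, it stays
rich after any one root is removed. Moreover, given three roots $l,j,j'$ on $\Gamma$, it
stays rich after removing $\{l,j\}$, or else after removing $\{l,j'\}$.
\end{Lem}

\begin{proof}
Let $d=\deg\Gamma$. As $\ell_\infty\notin\Gamma$, there are $d$ seam points on $\Gamma$ with
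a given generic real direction $v$. When $x$ tends to infinity along a line with direction
$\pm v$, the $d$ roots converge to these points. They do so from opposite sides for the two
signs, since $\im b\neq0$ on the seam. So a piece containing $e$ roots borders $2e$ of the $d$
points. Counting the pieces with $\im a>0$ shows that $d$ is even. If we remove $r$ roots, the
pieces left without a root border at most $2r$ of the points. This proves everything except
the last statement for $d=4$.

In that case let $i$ be the fourth root, and suppose neither $\{i,j\}$ nor $\{i,j'\}$ is rich.
Then the piece of $i$ is adjacent only to the piece of $l$, and the latter contains no other
root. So both pieces border exactly two points for each $v$, and they border only each other.
They therefore fill up the irreducible curve $\Gamma$, which is absurd.
\end{proof}

\section{There are no elliptic planes.}

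In this section we prove Theorem C. Suppose that an elliptic plane exists, and extend the
metric holomorphically to a small complex neighborhood $U$ of one of its points. The
meromorphic map $F(\cdot)$ on $TU$ is holomorphic outside a set of codimension at least two.
Let $\cM$ be the connected complex manifold of pairs $(v,\sigma)$, where $F(\cdot)$ is
holomorphic at $v\neq0$, and $\sigma$ is a $2$-plane with $v\in\sigma\subset F(v)$. Let $\cM_x$
be its fiber over $x\in U$.

The conclusions of Lemma \ref{flat} are expressed by analytic identities. So outside a proper
analytic subset of $\cM$, the vector $v$ is tangent to a germ of a complex flat, and
$\cJ,\theta,L,\cP,C,\Lambda$ are defined as before. Here $\sigma$ is viewed as an affine plane
based at $x$. The coefficients of $\det\theta$ are meromorphic on $\cM$, being rational
expressions in the metric, $R$, $F(\cdot)$ and $dF$.

We use {\it generic} to mean outside a countable union of proper analytic subsets, and by a
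{\it real point} of $\cM$ we mean one near the given elliptic plane. Real points are elliptic
by Lemma \ref{real}. An analytic identity that holds at generic real points, for all choices
of roots, holds on all of $\cM$.

The monodromy of $\cM$ permutes the components of $C$. Call an orbit a {\it class}. Given a
class, let $f$ be the reduced equation of the union of its dual curves $\Gamma^\vee$. The ratios
of the coefficients of $f$ are meromorphic, so
$$\mu(v,\sigma)=df_x(v)/f(x)$$
is a meromorphic function on $\cM$, homogeneous of degree one in $v$.

\begin{Lem}[Poles of $\mu$]\label{pole}
Let $x$ be generic. At a generic point of a polar hypersurface of $\mu|_{\cM_x}$, the flat and
the plane are generic, and $x$ is a generic point of $\Gamma^\vee$ for some $\Gamma$ in the
class. Moreover, $f(x)=0$ is a reduced local equation of the hypersurface.
\end{Lem}

\begin{proof}
The geodesic flow acts on $\cM$ by parallel transport. Along it, $\mu$ is the logarithmic
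derivative of the polynomial $t\mapsto f(tv)$. Near a generic point of any hypersurface in $\cM$,
we can scale the coefficients of this polynomial to be holomorphic and not all zero on the
hypersurface. So $\mu$ has no pole along a flow-invariant hypersurface.

A polar hypersurface is therefore generically transverse to the flow. Its generic points then have
a generic flat, a generic plane, and a generic line in that plane. Such a line meets the dual
curves transversally at generic points. Sard's theorem lets us restrict to $\cM_x$.
\end{proof}

We call such a point a {\it collision}. By biduality, $x^*$ is simply tangent there to $\Gamma$ at
one point, and is otherwise transverse to $C$. So two roots $j,j'$ come together, with slopes
$\zeta\pm\sqrt{f(x)}$ for a suitable normalization of $f$ and some holomorphic $\zeta$. They are
exchanged by a loop around the hypersurface. Note that $L$ is holomorphic at a collision.

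\begin{Lem}[Tangency]\label{tan}
Near a collision, let $A$ be a rotation or a holomorphic section of $L$. Suppose that
$\pi_{j'}[A,B]^h=0$ for all sections $B$ of $K_j$. Then $A$ is tangent to the polar hypersurface.
\end{Lem}

\begin{proof}
The bundle $K_j\oplus K_{j'}$ and the projection $\pi_j+\pi_{j'}$ extend holomorphically across the
hypersurface. By (F3), $B\mapsto(\pi_j+\pi_{j'})[A,B]^h$ is a holomorphic connection along $A$ on
this bundle. By hypothesis it preserves $K_j$. So the covariant derivative of $S$ is a bounded
endomorphism preserving $K_j$, and its trace on $K_j$ is $-\dim K_j\cdot A(a_j)$. Hence
$A(\sqrt{f(x)})$ is bounded, and $A(f(x))$ vanishes on the hypersurface.
\end{proof}

A frame in $\cP$ identifies the plane spanned by $e_1,e_2$ with $\mC^2$. So $f$ becomes a polynomial
on $\mC^2$ depending on the frame. Let $\delta_Af$ be its derivative along the horizontal vector $A$.
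Then $\eta=\delta f/f$ is a rational function on $\sigma$ with values in $\cJ^*$. Changing the
normalization of $f$ adds a constant to $\eta$. The derivative of $\mu(e_a,\sigma)$ along $A$ is
$\partial_a\eta(A)$. The key to Theorem C is the following:

\vskip 10pt
\noindent{\bf Assertion:} For at least one class, we have identically
\begin{equation}\label{star}
\partial_1\eta(A)=\partial_2\eta(SA)\qquad\text{for all }A\in L .
\end{equation}
\vskip 5pt

We postpone its proof, and first derive a contradiction from it. Fix such a class, and a generic real
plane $\sigma$ in a flat $F$.

\vskip 5pt
\noindent{\bf Claim 1:} The function $\eta$ is constant.

\begin{proof}
View $\theta_x(v)$ as a map $\cJ\to\cJ^*$, and consider the rational function
$$Y=\theta_x(e_1)^{-1}\partial_1\eta-\theta_x(e_2)^{-1}\partial_2\eta .$$
By \eqref{star}, $Y(x)$ is $\theta_x(e_1)$-orthogonal to $L_x$, so it lies in $L_x$. Lemma \ref{rat}
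gives $Y=0$. Thus there is a rational $Z:\sigma\to\cJ$ with $\partial_v\eta=\theta_x(v)Z$ for all $v$.

The function $\eta$ is holomorphic on the projective completion of $\sigma$, away from the dual curves,
none of which is a line. For each affine line $\lambda$ along which $Z$ has no pole, put
$\eta_\lambda(\ell)=\eta(\ell\cap\lambda)$. The domains of these functions cover $\Pi$. Integrating
$\partial_v\eta=\theta(\ell)Z$ along $\ell$ shows that $\theta^{-1}(\eta_\lambda-\eta_{\lambda'})$ is
holomorphic at generic points of $C$, hence wherever $\eta_\lambda$ and $\eta_{\lambda'}$ are both defined.

These differences form a cocycle with values in $\mathcal O(-1)\otimes\cJ$. As
$H^1(\Pi,\mathcal O(-1))=0$, there are holomorphic $h_\lambda$ such that the functions
$\eta_\lambda-\theta h_\lambda$ agree on overlaps. They then equal a constant $\eta_0$. For generic $x$, it
follows that $\theta^{-1}(\eta(x)-\eta_0)$ is a holomorphic section of $\mathcal O(-1)\otimes\cJ$ on the
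line $x^*$. So $\eta(x)=\eta_0$.
\end{proof}

\noindent{\bf Claim 2:} Some elliptic plane in $F$ has $\ell_\infty\in C$.

\begin{proof}
By Claim 1, the polynomial $f$ is constant up to scale along horizontal curves in $\cP$. By (F1), the same
holds along the flows of the Killing fields $\theta(A,B)$ of $F$. Consider the hypersurface $\det\theta=0$
in the Grassmannian of complex projective lines of $F$. Let $\mathcal C$ be the union of its components that
contain the curves of our class. Then $\mathcal C$ is invariant under all these flows.

The stabilizer $H$ of $\mathcal C$ in $\operatorname{Isom}(F)$ is a real algebraic group. So its translations
form a linear subspace $V$, and $H/V$ is compact. Hence $H$ has an orbit of the form $o+V$. The fields
$\theta(A,B)$ are tangent to this orbit, which means that $\theta_o(v)=\theta_o(v')$, where $v'$ is the
orthogonal projection of $v$ to $V$.

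By Lemmas \ref{par} and \ref{rat}, every direction of $\sigma$ is regular at $o$. So no line through $o$ in the
plane spanned by $e_1',e_2$ is focal, and this plane is elliptic by Lemma \ref{par}(2). By Lemma \ref{rat},
$e_1'$ is regular. In the same way, the plane $\sigma'$ through $o$ spanned by $e_1',e_2'$ is elliptic. Now
$\mathcal C$ cuts out a non-empty curve in the dual plane of $\sigma'$. This curve is invariant under the
translations of $\sigma'$, so it contains $\ell_\infty$.
\end{proof}

Claim 2 contradicts Lemma \ref{real}. So Theorem C is reduced to the Assertion.

\begin{proof}[Proof of the Assertion]
Suppose that \eqref{star} fails for every class. Steps 1 to 3 will produce a collision at which some third
eigenspace is transverse to the polar hypersurface. Steps 4 and 5 will show that no such collision exists.

\vskip 5pt
\noindent{\bf Step 1:} Let $\ell_i$ be a root at a generic real point. A rational function $Y$ on $\ell_i$, with
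values in $\bigoplus_{j\neq i}K_j$ near $x$, is zero.
\vskip 5pt

First note that every class has collisions. Otherwise $\mu$ is holomorphic on $\cM_x$ for generic $x$. It is then
independent of $\sigma$, which ranges over a projective space. By Hartogs' theorem and homogeneity, it is a linear
form $\mu_x$ in $v$. So $\partial_a\eta(A)=\mu_x(\nabla_{e_a}A)$ for $A\in L$, and \eqref{SB} gives \eqref{star}.

Now $s_Y$, formed with $\lambda=\ell_i$, lies in $\Lambda$ near every root other than $\ell_i$. By Lemmas \ref{seam}
and \ref{rich}, it has no pole along any component of $C$, except possibly a conic $\Gamma$ through $\ell_i$.

For each of the two roots on such a conic, consider the space of $\cJ^*$-valued polynomials $\varphi$ of a given
degree with $\theta^{-1}\varphi\in\Lambda$ near that root. It is cut out by holomorphic linear equations, so it is
generically a holomorphic bundle. Near a collision, the two roots lie in one small disk in $\Gamma$ on which $\Lambda$
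is defined, so the two spaces agree. By analytic continuation they agree at generic real points. After multiplication
by a polynomial not vanishing identically on $\Gamma$, the map $s_Y$ has the form $\theta^{-1}\varphi$. So it lies in
$\Lambda$ on both pieces of $\Gamma$, and has no pole along $\Gamma$ either. Taking residues, $Y=0$.

\vskip 5pt
\noindent{\bf Step 2:} Let $A,B$ be sections of $K_i$, let $G$ be a section of $\bigoplus_{j\neq i}\cE_j$, and let
$\varrho$ be a rotation. Then
\begin{equation}\label{br}
[A,B]^h\in K_i,\qquad[\varrho,A]\in K_i,\qquad\pi_i[G,A]^h\in K_i .
\end{equation}
Moreover, $K_i$ defines a foliation of the space of flats through $x$, and the flats in a leaf fill an open subset of a
linear subspace $W\subset T_xU$.
\vskip 5pt

Choose $A,B$ as in Lemma \ref{res}(3). Then $(1-\pi_i)[A,B]^h$ and $(1-\pi_i)[\varrho,A]$ are rational along $\ell_i$. They
lie in $L$ by (F3), so they vanish by Step 1. Next, $\theta(e_2)([G,A]^h,B)$ is tensorial in $G$, so it equals
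$\theta(e_2)(Y,G)$ for a unique $Y\in\bigoplus_{j\neq i}\cE_j$. This $Y$ is rational along $\ell_i$. By (F3) it is orthogonal
to each $K_j$, so it lies in $\bigoplus_{j\neq i}K_j$. Again $Y=0$, which proves \eqref{br}.

The first two relations say that $K_i$ is integrable and locally independent of the frame. By \eqref{SB}, the space
$N_i=\nabla_{e_2}K_i$ then contains $\nabla_vK_i$ for all $v\in T_xF$. Put $W=T_xF\oplus N_i$. Its orthogonal complement
consists of the vectors $G(x)$, since
$$\langle\nabla_{e_1}B,G(x)\rangle=\theta(e_1)(B,G)=0 .$$
Differentiate this identity along $A$, which fixes $x$. The derivative of $G(x)$ has normal part $[A,G]^h(x)$. So the
derivative of $\nabla_{e_1}B$ pairs with $G(x)$ to give $-\theta(e_1)(B,[A,G]^h)$, which is zero by \eqref{br}. The
derivatives $\nabla_{e_a}A$ of the frame also lie in $W$. Hence $W$ is constant along the leaf, and the flats of the leaf fill
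an open subset of it by a dimension count.

\vskip 5pt
\noindent{\bf Step 3:} Every class has a collision of roots $j,j'$ at which $\delta_Af(x)\neq0$, for some third root $l$ and
some $A\in K_l$.
\vskip 5pt

Fix a generic $x$. By \eqref{br} and Lemma \ref{tan}, rotations are tangent to the polar hypersurfaces of $\mu$. So for generic
$v$, the function $\mu(v,\cdot)$ has no poles, and is constant. We may thus view $\mu$ as a meromorphic function on $T_xU$.

Suppose $\mu$ restricts to a linear form on each of the spaces $W$ attached to a root $l$. Then \eqref{star} holds for
$A\in K_l$, exactly as in Step 1. So there is a root $l$ for which this fails. Parametrize its local leaves by a polydisk, with
linear spaces $W_z$. For generic $z$, the restriction $\mu|_{W_z}$ has a polar hypersurface $Z_z$. Consider the map
$$\varepsilon:\{(z,v):v\in W_z\}\to T_xU,\qquad\varepsilon(z,v)=v .$$

Let $\sigma$ be a generic plane in a flat $F$ of the leaf $z$. At $v\in\sigma$, the Jacobian of $\varepsilon$ is the determinant of
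$\nabla_v:L/K_l\to N/N_l$. So it vanishes only in the directions of the roots other than $l$. On the other hand, if $v\in\sigma$ is
not in the direction of $\ell_l$, then $\nabla_v:K_l\to N_l$ is an isomorphism. The flats of the leaf then foliate a neighborhood of
$v$ in $W_z$, and $\mu|_{W_z}$ is holomorphic at $v$. The cone $Z_z$ must meet $\sigma$, so it contains the direction of $\ell_l$.
Hence $\varepsilon$ is a local biholomorphism at generic points of $Z_z$.

As $z$ varies, the $Z_z$ therefore sweep out an open part of a polar hypersurface of $\mu$. Choose a collision in it. Near the
collision, the $W_z$ define a holomorphic foliation transverse to the hypersurface. By analytic continuation, this foliation is tangent
to $T_xF\oplus N_l$ for some root $l$. It is single-valued, so $l$ is neither $j$ nor $j'$. As the hypersurface is a union of flats,
some $A\in K_l$ is transverse to it. This completes Step 3.

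\vskip 5pt
The conclusion of Step 3 implies the following property of $\theta$ and its derivatives. Being the failure of an analytic identity, it
holds for every component $\Gamma$ in every generic plane.
\begin{equation}\label{move}
\begin{gathered}
\text{For generic $\ell\in\Gamma$, there are a root $\ell_l\neq\ell$ at $p(\ell)$}\\
\text{and a vector $G\in\cE_l$ with $\delta_Gf(p(\ell))\neq0$.}
\end{gathered}
\end{equation}

\noindent{\bf Step 4:} In a generic real plane, there is a finite set in $C$ such that $\Lambda$, starting from any piece, can be
analytically continued along all paths in $C$ avoiding this set.
\vskip 5pt

Complexify $\cP$ near the flat, allowing $x$ to range over the whole complex flat. The forms $\theta$ and the connection extend by
equivariance. Let $\widetilde\cP$ be the manifold of pairs (frame, root $\ell_i$) with $x$ simple. The germ of $K_i$ on $\widetilde\cP$
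can be continued in two ways:
\begin{itemize}
\item[(i)] by translating $x$ along $\ell_i$, using Lemma \ref{res}(3);
\item[(ii)] along the flow of a field $V$ which is a rotation or a section of $\bigoplus_{j\neq i}\cE_j$. Indeed, by \eqref{br}, $K_i$ is
parallel for the connection $B\mapsto\pi_i[V,B]^h$ on $\cE_i$, which is defined on all of $\widetilde\cP$.
\end{itemize}
Every continuation again satisfies \eqref{br}. It defines a module $\Lambda$ by the basis in Lemma \ref{res}(2), and is recovered from it as
in Lemma \ref{res}(1), since these are analytic identities. So both moves can be repeated.

Consider the field (i), together with the fields (ii) conjugated by translations along $\ell_i$. We claim that they span the tangent space of
$\widetilde\cP$, for generic $\ell_i\in C$. They span the fibers of the map to the space of triples $(F,\sigma,\ell_i)$, so we may work in that
space.

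Rotations about the various points of $\ell_i$ give all motions of $\sigma$ within $F$. Next, suppose $\varphi\in\cJ^*$ annihilates
$\bigoplus_{j\neq i}\cE_j(y)$ for generic $y\in\ell_i$. Then $\theta^{-1}\varphi$ has no pole at the other roots of $y$, and these sweep out every
component of $C$. Being holomorphic and homogeneous of degree $-1$, it is zero. So we get all motions of $F$. Finally, let $y\to p(\ell_i)$ along
$\ell_i$, and let $G(y)\in\cE_l(y)$ converge to the vector in \eqref{move}. Along $G(y)$, the slope $\zeta\pm\sqrt f$ of $\ell_i$ has unbounded
derivative, while $(F,\sigma)$ has bounded velocity. After rescaling, the limit is a non-zero vector tangent to $C$. This proves the claim. The
vectors involved are algebraic in $(\ell_i,y)$, so only finitely many $\ell_i$ are exceptional.

Near a point where these fields span, choose a basis among them. The composition of their flows is a local biholomorphism in the flow times,
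uniformly in the starting point. So the point has a neighborhood with the following property: any continuation of $K_i$ to a germ at a point of the
neighborhood extends to all of it. Covering a path by such neighborhoods completes Step 4.

\vskip 5pt
\noindent{\bf Step 5:} Let $l,j,j'$ be distinct roots at a generic real point, with $j,j'$ on the same component $\Gamma$. Then
$\pi_{j'}[K_l,K_j]^h=0$ or $\pi_j[K_l,K_{j'}]^h=0$.
\vskip 5pt

For any three distinct roots $\alpha,\beta,i$, the expression $\pi_i[A,B]^h$ is tensorial in $A\in\cE_\alpha$ and $B\in\cE_\beta$. This tensor is
defined at all simple points of the complex plane. By (F3), it maps $K_\alpha\times K_\beta$ into $K_i$. We first show:
\begin{equation}\label{swap}
\begin{gathered}
\text{if the roots other than $\alpha,\beta$ on the component of $i$}\\
\text{form a rich set, then }\pi_i[K_\alpha,K_\beta]^h=0 .
\end{gathered}
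\end{equation}

Let $i'\neq\alpha,\beta,i$ be a root on that component, and let $g$ be a generic path in it from $\ell_{i'}$ to $\ell_i$. Move $x$ along $\ell_i$
by setting $x(t)=\ell_i\cap g(t)$, stopping just short of $p(\ell_i)$. Go once around the dual curve there, and return the way we came. This loop
exchanges the roots $i$ and $i'$, while every other root retraces its path. So continuation along it, which is possible by Step 4, leaves $K_\alpha$
and $K_\beta$ unchanged. It replaces $K_i$ by the continuation $gK_{i'}$ of $K_{i'}$ along $g$. Hence $\pi_i[K_\alpha,K_\beta]^h$ lies in $K_i$ and
in all the spaces $gK_{i'}$.

Now take two roots other than $\alpha,\beta$ in adjacent pieces. Continue their modules $\Lambda$ within these pieces to a common generic seam point,
and from there along one and the same path to $\ell_i$. (If one of the two roots is $i$, use the path back through its own piece.) By Lemma
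\ref{seam}, the common sections of the two modules are holomorphic. By Lemma \ref{res}(2), the two resulting subbundles of $\cE_i$ meet trivially at
generic points. This proves \eqref{swap}.

If $l$ lies on $\Gamma$, Step 5 follows from \eqref{swap} and Lemma \ref{rich}. So let $l$ lie on another component $\Gamma'$. Take $G\in\cE_l$,
$B\in K_j$ and $B'\in K_{j'}$. By \eqref{swap}, $\pi_l[B,B']^h=0$. So (F2) gives
$$\theta(e_a)([G,B]^h,B')=-\theta(e_a)([B',G]^h,B),\qquad a=1,2 .$$
Let $T(B,B')$ be the common value for $a=2$. The case $a=1$ says that $T(B,SB')=T(SB,B')$. As $S$ has different eigenvalues on $K_j$ and $K_{j'}$, we
get $T=0$. In other words $\pi_{j'}[G,B]^h\in K_{j'}$.

This holds for all roots $l$ on $\Gamma'$ and all roots $j'\neq j$ on $\Gamma$. Along $\ell_j$, choose rational sections $B$ of $K_j$, and $G$ of the
sum of the $\cE_l$ with $l$ on $\Gamma'$. The sum over $j'$ of the $\pi_{j'}[G,B]^h$ is then rational along $\ell_j$, so it vanishes by Step 1. This
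completes Step 5.

\vskip 5pt
By analytic continuation, one of the two relations in Step 5 holds near the collision found in Step 3. Lemma \ref{tan} then gives $\delta_Af(x)=0$ for
all $A\in K_l$, a contradiction. This proves the Assertion.
\end{proof}

The proofs of Theorem C and Theorem A are now complete.

\section{Some applications.}

We now allow $X$ to have any rank. Our first corollary describes the manifolds to which Theorem A does not apply.

\begin{Cor}[Diameter rigidity]\label{diam}
Let $X$ be a real analytic Hadamard manifold which is neither a product nor a higher rank symmetric space. Then the vectors of rank one form an open
dense set of full measure. In particular, almost every geodesic bounds no half-flat, and the Tits boundary of $X$ has diameter greater than $\pi$.
\end{Cor}

\begin{proof}
By Theorem A we have $k=1$, and the regular vectors form the complement of a proper analytic subset. A geodesic bounding a half-flat has rank at least
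two. The endpoints of a geodesic bounding no half-flat have Tits distance greater than $\pi$ (see \cite[II.4]{Ba2}).
\end{proof}

Next we turn to asymptotic cones $Cone(X)$, formed with a fixed basepoint and any choice of scales and ultrafilter. We use \cite[Theorem B]{FrLa}: in a
locally compact CAT(0)-space, if the ultralimit of a geodesic bounds a half-flat in the cone, then the geodesic bounds a half-flat. The next result
removes the compact quotient from the splitting criterion in \cite[Corollary 5.3]{FrLa}, for analytic metrics.

\begin{Cor}[Splittings are visible at large scale]
Let $X$ be a real analytic Hadamard manifold. Then $Cone(X)$ is a non-trivial metric product if and only if $X$ is a non-trivial Riemannian product.
\end{Cor}

\begin{proof}
A splitting of $X$ clearly gives a splitting of the cone. Conversely, suppose the cone splits. Every point of the cone lies on a line through the
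basepoint, so each factor contains a line through its basepoint. Hence every line through the basepoint of the cone lies in a $2$-flat. By the theorem
just quoted, every geodesic of $X$ bounds a half-flat. By Corollary \ref{diam}, $X$ is a product or an irreducible higher rank symmetric space. In the
second case the cone is an irreducible Euclidean building by Kleiner-Leeb \cite{KlL}, and so does not split.
\end{proof}

For some classes of metrics, analyticity is automatic.

\begin{Cor}[Einstein manifolds]
Let $M$ be a complete Einstein manifold of non-positive sectional curvature and higher rank. Then the universal cover of $M$ is a Riemannian product or
a symmetric space.
\end{Cor}

\begin{proof}
Einstein metrics are real analytic in harmonic coordinates (DeTurck-Kazdan \cite{DK}), so Theorem A applies.
\end{proof}

\noindent{\bf Remarks: (1)} Homogeneous metrics are analytic too, so Theorem A contains the rank rigidity theorem for homogeneous Hadamard manifolds
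\cite{He}.

\noindent{\bf (2)} The sign of the curvature cannot be dropped: Spatzier-Strake \cite{SpSt} constructed compact, irreducible, non-symmetric manifolds of
higher rank and non-negative curvature. Nor can completeness be dropped. The punctured Euclidean cone over a manifold of curvature at most $1$ is
non-positively curved, and each of its geodesics lies in a totally geodesic flat surface.

\noindent{\bf (3)} Several of the tools are borrowed. Regular vectors and their flats come from \cite{BBE}, and the idea of finishing with Berger's
holonomy theorem is Ballmann's \cite{Ba1}. Focal loci belong to the classical theory of congruences of lines. Lemma \ref{res} is a form of the Penrose
transform, and the cocycle argument in Claim 1 of Section 5 is the usual computation for the cokernel of a linear determinantal representation (see
\cite{Bea}).

\end{document}
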